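\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cK}{\mathcal K}
\newcommand{\cV}{\mathcal V}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}
\newcommand{\cG}{\mathcal G}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title[Global dynamics near multi-solitons for the cubic NLS]{Global dynamics near multi-solitons for the cubic Schr\"odinger equation in three dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

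\begin{abstract}
The dynamics of the three-dimensional focusing cubic Schr\"odinger equation are understood below the ground state energy and, for radial data, slightly above it. We carry this study to a full $H^1$ neighborhood of any solution that splits into $N$ ground states with distinct velocities and a free wave of any size. Nearby solutions that obey a prescribed $H^1$ bound resolve into a subfamily of the solitons and a free wave, and all $2^N$ subfamilies occur. Every other nearby solution blows up in finite time, unless two solitons collapse almost simultaneously, a case that we leave undecided. We deduce that every such multi-soliton is strongly unstable. The proof rests on an ejection lemma for several solitons and on a one-pass lemma for one soliton inside a large solution.
\end{abstract}

\maketitle

\section{Introduction}

We study the focusing cubic Schr\"odinger equation
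\begin{equation}\label{NLS}
i\partial_tu+\Delta u+|u|^2u=0,\qquad (t,x)\in\R\times\R^3,
\end{equation}
for data in $H^1(\R^3)$, with no symmetry or decay assumption. It is a basic model of wave collapse in optics and plasma physics. It is invariant under translations, phase rotation, time reversal, the scaling $\alpha u(\alpha^2t,\alpha x)$, and the Galilean boost $e^{i(\xi\cdot x-|\xi|^2t)}u(t,x-2\xi t)$.

The Cauchy problem is locally well posed \cite{Caz}, and the forward lifespan $T_+(u)$ can be finite only if the $H^1$ norm diverges. Put
\[
M(u)=\|u\|_2^2,\quad A(u)=\|\nabla u\|_2^2,\quad B(u)=\|u\|_4^4,\quad E=\tfrac12A-\tfrac14B,\quad K=A-\tfrac34B=3E-\tfrac12A.
\]
The mass $M$ and the energy $E$ are conserved. The ground state $Q$ is the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$. It satisfies $K(Q)=0$ and gives equality in Weinstein's sharp inequality (see \cite{DR})
\begin{equation}\label{GN}
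B(\varphi)\le C_{GN}M(\varphi)^{1/2}A(\varphi)^{3/2}.
\end{equation}
For $\pi=(\alpha,\xi,y,\theta)\in(0,\infty)\times\R^3\times\R^3\times\R$, let
\[
G_\pi\varphi(x)=e^{i(\xi\cdot(x-y)+\theta)}\alpha\varphi(\alpha(x-y)),\qquad Q_\pi=G_\pi Q.
\]
Then $Q_{\pi(t)}$ solves \eqref{NLS} when $\dot\pi=\mathfrak f(\pi):=(0,0,2\xi,\alpha^2+|\xi|^2)$. These are the solitons.

Below the ground state there is a dichotomy. Its blow-up half was obtained for general data only recently, by Yang.

\begin{theorem}[\cite{DHR,HR,Yang}]
Let $M(u)=M(Q)$ and $E(u)<E(Q)$. Then $u$ scatters if $A(u(0))<A(Q)$, and $u$ blows up in finite time if $A(u(0))>A(Q)$.
\end{theorem}

The threshold was treated by Duyckaerts and Roudenko. We state their result with time reversed.

\begin{theorem}[\cite{DR}]\label{thm:DR}
There are solutions $W^\pm$ with $\|W^\pm(t)-e^{it}Q\|_{H^1}\lesssim e^{ct}$ as $t\to-\infty$ and $\pm(A(W^\pm)-A(Q))>0$, such that $W^-$ scatters as $t\to\infty$ and $T_+(W^+)<\infty$. If $M(u)=M(Q)$ and $E(u)=E(Q)$, then $A(u(t))-A(Q)$ has a constant sign. Up to translations, phase and time reversal:
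\begin{enumerate}
\item[(a)] if it is negative, $u$ scatters in both time directions or $u=W^-$;
\item[(b)] if it is zero, $u=e^{it}Q$;
\item[(c)] if it is positive and $xu\in L^2$, the lifespan of $u$ is bounded or $u=W^+$.
\end{enumerate}
\end{theorem}

We normalize $T_+(W^+)=1$. Slightly above the threshold, Nakanishi and Schlag \cite{NS} classified the radial solutions of \eqref{NLS}. Their method combines ejection along the unstable mode with a virial argument that forbids a return, the one-pass lemma. It has since been applied to the energy-critical Hartree equation by Li, Liu and Xu \cite{LLX}, whose paper is our starting point, and to the Zakharov system by Guo and Nakanishi \cite{GN}. See \cite{Nak} for a survey with open questions. In these works the total energy is close to that of a single ground state.

Here we apply the method at arbitrarily large energy. We call a solution $U$ on $[0,\infty)$ an \emph{$N$-soliton with radiation} if there are $\alpha_j>0$, distinct $\xi_j\in\R^3$, $v\in H^1$, and functions $y_j,\theta_j$ such that, as $t\to\infty$,
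\begin{equation}\label{multi}
\Big\|U(t)-\sum_{j=1}^NQ_{(\alpha_j,\xi_j,y_j(t),\theta_j(t))}-e^{it\Delta}v\Big\|_{H^1}\to0,\qquad \frac{y_j(t)}t\to2\xi_j.
\end{equation}
For $N=0$ this is scattering. C\^ote, Martel and Merle \cite{CMM} constructed such solutions with $v=0$ for all choices of $(\alpha_j,\xi_j)$. We answer two questions about them. Does soliton resolution hold for the bounded solutions near $U$, including those that leave its orbit? Is $U$ strongly unstable, that is, a limit of solutions that blow up in finite time?

Fix $U$ and write $[N]=\{1,\dots,N\}$. Let $r=\frac12\min_{j\ne k}|\xi_j-\xi_k|$, with $r=1$ if $N=1$. For a solution $u$, we follow the $j$-th soliton through
\[
\beta_j(t)=\frac1{\alpha_jB(Q)}\int_{|x-2\xi_jt|<rt}|u(t,x)|^4\,dx,
\]
which tends to $1$ when $u=U$.

\begin{theorem}\label{thm:main}
Let $U$ be an $N$-soliton with radiation, $N\ge1$. There are constants $\Lambda_0,T_*$ with the following property. For every $\e>0$ there is an $H^1$ neighborhood $\mathcal U$ of $U(0)$ such that each solution with $u(0)\in\mathcal U$ satisfies one of the following.
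\begin{enumerate}
\item[(1)] $T_+(u)=\infty$ and $\sup_{t\ge0}\|u(t)\|_{H^1}\le\Lambda_0$. For some $J\subset[N]$, $u$ is a $|J|$-soliton with radiation, with parameters within $\e$ of $(\alpha_j,\xi_j)_{j\in J}$.
\item[(2)] $T_+(u)<\infty$.
\item[(3)] $T_+(u)=\infty$, and there are $j\ne k$ and times $t,t'\ge1/\e$ with $|t-t'|\le T_*$, $\beta_j(t)>1/\e$ and $\beta_k(t')>1/\e$.
\end{enumerate}
In particular, for every $\Lambda$, each solution with $\sup_{0\le t<T_+}\|u(t)\|_{H^1}\le\Lambda$ and $u(0)$ close enough to $U(0)$ satisfies {\rm(1)}.
\end{theorem}

Let $\cG_J\subset\mathcal U$ be the set of data for which (1) holds with the set $J$. All these behaviors occur, and so does blow-up.

\begin{theorem}\label{thm:exist}
Let $\e$ be small.
\begin{enumerate}
\item[(1)] $U(0)$ lies in the closure of $\cG_J$ for every $J\subset[N]$. In particular, it is a limit of scattering data.
\item[(2)] Every neighborhood of $U(0)$ contains a nonempty open set of data with $T_+<\infty$.
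\item[(3)] Near $U(0)$, the set $\cG_{[N]}$ is a Lipschitz submanifold of $H^1$ of codimension $N$.
\end{enumerate}
\end{theorem}

\begin{remark}
Some comments are in order.
\begin{enumerate}
\item We do not know whether case (3) of Theorem \ref{thm:main} ever occurs. For $N\ge2$ we therefore fall short of proving that \emph{every} nearby solution resolves or blows up. The obstacle is that two collapsing solitons might exchange energy at very high frequency. Case (3) is void for $N=1$, and it affects neither the last assertion of Theorem \ref{thm:main} nor Theorem \ref{thm:exist}.

\item Stability of sums of stable Schr\"odinger solitons was studied in \cite{MMT,Per,RSS}. For unstable solitons, center-stable manifolds were built by Schlag \cite{Sch} and Beceanu \cite{Bec2} for one soliton of \eqref{NLS}, by Chen and Moutinho \cite{CM} for multi-solitons on the line, and by Chen and Jendrej \cite{CJ} for Klein--Gordon multi-solitons. These multi-soliton results concern solutions that keep all their solitons. C\^ote and Le Coz \cite{CL} showed that solutions can leave the orbit of a fast multi-soliton, without determining their fate. The closest classification is that of Ishizuka and Nakanishi \cite{IN} for two solitons of the damped Klein--Gordon equation. We also recall that Nakanishi has lectured on the undamped Klein--Gordon problem.

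\item For Klein--Gordon equations, blow-up is local because the speed of propagation is finite. For \eqref{NLS} our substitute is Lemma \ref{lem:wall}, which encloses a collapsing soliton between six planes and solves a boundary value problem outside them. It needs an a priori bound, Lemma \ref{lem:apriori}. The idea behind that bound, a solution-dependent virial weight built by slope-constrained projection and logarithmic averaging, belongs to \cite{Yang,FTB}. We include a proof because we need the bound at all energies. The last step of the one-pass lemma uses an inequality of Banica \cite{Ban}, as in \cite{DR}.
\end{enumerate}
\end{remark}

Section \ref{sec:not} collects the linear theory. Section \ref{sec:props} contains the ejection lemma and the statements of the other main propositions. The one-pass lemma is proved in Section \ref{sec:one}, and the behavior after ejection is determined in Section \ref{sec:after}. The two theorems follow in Sections \ref{sec:main} and \ref{sec:exist}.

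\section{Notation}\label{sec:not}

Implicit constants may depend on $N$, $(\alpha_j,\xi_j)$ and $v$. We write $\la f,g\ra=\Re\int f\bar g$, and $P_{>\lambda}$, $P_{\le\lambda}$ are smooth frequency cut-offs. Let
\[
X(I)=L^2(I;W^{1,6}),\qquad X^*(I)=L^2(I;W^{1,6/5}).
\]
For $T\in I$, the endpoint Strichartz estimate \cite{Caz} reads
\[
\|\eta\|_{L^\infty(I;H^1)}+\|\eta\|_{X(I)}\lesssim\|\eta(T)\|_{H^1}+\|(\partial_t-i\Delta)\eta\|_{X^*(I)}.
\]
We use two standard facts on bounded time intervals. An $H^1$ bound on a solution bounds all its Strichartz norms. An approximate solution with bounded norms and small error in $X^*$ stays $H^1$-close to any exact solution with nearby data.

Linearizing \eqref{NLS} at $e^{it}Q$ gives the real-linear operator
\[
\cA h=i(\Delta h-h+\cV h),\qquad \cV h=2Q^2h+Q^2\bar h.
\]
It is skew for the symplectic form $\la if,g\ra$. This form is nondegenerate on the tangent space of the soliton family,
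\[
\cK=\operatorname{span}_\R\{iQ,\ \partial_kQ,\ ix_kQ,\ Q+x\cdot\nabla Q\}.
\]
We have $\cA\cK\subset\cK$ and $\cA^2\cK=0$.

\begin{proposition}[\cite{DR,Sch}]\label{prop:spec}
There are $\mu>0$ and Schwartz functions $Y^\pm$ with $\cA Y^\pm=\pm\mu Y^\pm$, $\la iY^+,Y^-\ra\neq0$ and $\la\nabla Q,\nabla Y^+\ra>0$. Let $P_d$ be the symplectic projection onto $\cK\oplus\R Y^+\oplus\R Y^-$. Then
\[
\|e^{t\cA}(1-P_d)\|_{L^2\to L^2}\lesssim1,\qquad \|e^{t\cA}(1-P_d)\|_{L^1\to L^\infty}\lesssim|t|^{-3/2}.
\]
\end{proposition}

The spectral conditions used in \cite{Sch} are the gap property and the absence of embedded eigenvalues. As in \cite{NS}, we rely on their computer-assisted verification in \cite{DS,MS}; see also \cite{CHS,LY}.

Let $Z^\pm$ be the multiple of $iY^\mp$ with $\la Y^\pm,Z^\pm\ra=1$. It annihilates $\cK$ and $Y^\mp$, and $\la\cA h,Z^\pm\ra=\pm\mu\la h,Z^\pm\ra$. We damp the discrete modes by setting
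\[
\widetilde\cA=\cA-2\mu P_d=i(\Delta-1)+\cW,\qquad \cW=i\cV-2\mu P_d.
\]
With $\omega=(1+|x|^2)^{-1}$, Proposition \ref{prop:spec} gives
\begin{equation}\label{decay}
\|\omega e^{t\widetilde\cA}\omega\|_{L^2\to L^2}\lesssim(1+t)^{-3/2},\qquad t\ge0.
\end{equation}
Finally, $v_j$ denotes the forward scattering datum of $W^-$ after scaling by $\alpha_j$ and boosting by $\xi_j$. Translations and phase rotations of that solution do not change $|\widehat{v_j}|$.

\section{Propositions for the main theorem}\label{sec:props}

\subsection{Orthogonal decomposition}
Let $J\subset[N]$. We say that $u$ is \emph{$(J,\e)$-prepared at time $T$} if $T\ge1/\e$ and there are a free wave $R(t)=e^{it\Delta}R(0)$ and parameters $\pi_j=(\tilde\alpha_j,\tilde\xi_j,y_j,\theta_j)$, $j\in J$, such that
\begin{gather}
\Big\|u(T)-\sum_{j\in J}Q_{\pi_j}-R(T)\Big\|_{H^1}\le\e,\qquad |\tilde\alpha_j-\alpha_j|+|\tilde\xi_j-\xi_j|+|y_j/T-2\xi_j|\le\e,\notag\\
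\|R\|_{X([T,\infty))}+\|R\|_{L^\infty([T,\infty);L^4)}\le\e,\qquad |\widehat{R(0)}|\le|\widehat v|+\sum_{j\notin J}|\widehat{v_j}|.\label{rad}
\end{gather}
Thus $R$ is bounded in $H^1$, but it need not be small there.

For $t\ge T$, as long as $u$ is $L^4$-close to such a sum of separated solitons, the implicit function theorem gives locally unique $C^1$ parameters $\pi_j(t)$ with
\[
u=\sum_{j\in J}Q_{\pi_j}+\eta,\qquad \la iG_{\pi_j}^{-1}\eta,\phi\ra=0\quad(\phi\in\cK).
\]
At time $T$ this moves the parameters by $O(\e)$. Put
\[
a_j^\pm=\la G_{\pi_j}^{-1}\eta,Z^\pm\ra,\qquad a^\pm=(a_j^\pm)_{j\in J},\qquad m_j=\dot\pi_j-\mathfrak f(\pi_j).
\]
With $\cV_\pi\eta=2|Q_\pi|^2\eta+Q_\pi^2\bar\eta$, the equation becomes
\begin{equation}\label{eta}
\partial_t\eta=i\Delta\eta+i\sum_j\cV_{\pi_j}\eta-\sum_jm_j\cdot\partial_\pi Q_{\pi_j}+i\mathcal N.
\end{equation}
Here $\mathcal N$ consists of the cubic terms that contain at least two factors $\eta$ or two different solitons. Suppose that $\|\eta\|_{H^1}\lesssim1$, that $\|\eta\|_4$ is small, and that $|y_j-y_k|\ge rt$ for $j\ne k$. Then
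\begin{align}
\|\mathcal N\|_{W^{1,6/5}}&\lesssim\|\eta\|_4\|\eta\|_{W^{1,6}}+t^{-2},\label{N}\\
|m_j|+|\dot a_j^\pm\mp\mu\tilde\alpha_j^2a_j^\pm|&\lesssim\min(\|\eta\|_4,\|\eta\|_6)^2+t^{-2}.\label{mod}
\end{align}
The first bound follows from H\"older's inequality and $\|\eta\|_3^2\le\|\eta\|_2^{2/3}\|\eta\|_4^{4/3}$. For the second, let $h=G_{\pi_j}^{-1}\eta$. Then $\partial_th-\tilde\alpha_j^2\cA h$ is an element of $\cK$ of size comparable to $|m_j|$, plus a remainder. Tested against a Schwartz function, the remainder is bounded by the right side of \eqref{mod} plus $(\|\eta\|_4+t^{-2})\sum_k|m_k|$. Testing against $i\cK$ and $Z^\pm$ gives \eqref{mod}.

\subsection{Linear evolution around several solitons}
Let $G_j(t)=G_{(\alpha_j,\xi_j,y_j(t),\theta_j(t))}$ be the frame with frozen scale and frequency. The next proof adapts Beceanu's perturbation argument \cite{Bec1}.

\begin{proposition}[Linear estimate]\label{prop:lin}
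There is $\delta_L>0$ with the following property. Suppose that on $I=[T,T']$
\[
|\dot y_j-2\xi_j|+|\dot\theta_j-\alpha_j^2-|\xi_j|^2|\le\delta_L,\qquad |y_j-y_k|\ge1/\delta_L\quad(j\ne k).
\]
If $\eta\in C(I;H^1)$ solves $\partial_t\eta=i\Delta\eta+\sum_j\alpha_j^2G_j\cW G_j^{-1}\eta+F$, then, uniformly in $I$,
\[
\|\eta\|_{X(I)}+\|(\partial_t-i\Delta)\eta\|_{X^*(I)}\lesssim\|e^{i(t-T)\Delta}\eta(T)\|_{X(I)}+\|F\|_{X^*(I)}.
\]
\end{proposition}

\begin{proof}
By the Strichartz estimate it suffices to bound $z_j=\omega G_j^{-1}\eta$ in $L^2H^1$. The operators $\cW_k=\alpha_k^2\omega^{-1}\cW\omega^{-1}$ are bounded on $H^1$. Duhamel's formula gives
\[
z_j=h_j+\sum_kS_{jk}\cW_kz_k,\qquad S_{jk}z(t)=\int_T^t\omega G_j(t)^{-1}e^{i(t-s)\Delta}G_k(s)\omega z(s)\,ds,
\]
where $\|h_j\|_{L^2H^1}$ is bounded by the right side of the claim. Let $S_j^0$ be the operator with kernel $\omega e^{i\alpha_j^2(t-s)(\Delta-1)}\omega$.

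First, $1-S_j^0\cW_j$ is bounded below on $L^2H^1$, uniformly in $I$. Indeed, if $z-S_j^0\cW_jz=h$, then $z=h+\omega\zeta$, where
\[
\partial_t\zeta=\alpha_j^2\widetilde\cA\zeta+\omega\cW_jh,\qquad\zeta(T)=0.
\]
By \eqref{decay} and Young's inequality, $\|\omega\zeta\|_{L^2L^2}\lesssim\|h\|_{L^2L^2}$. The same argument then bounds $\omega\nabla\zeta$, since $\omega^{-1}[\nabla,\cW]\omega^{-1}$ is bounded on $L^2$.

It remains to show that $S_{jk}-\delta_{jk}S_j^0\to0$ in operator norm as $\delta_L\to0$. All the kernels have norm $O((1+t-s)^{-3/2})$ on $H^1$, so the region $t-s>L$ contributes $O(L^{-1/2})$. Fix $L$. By Cauchy--Schwarz it suffices to prove that the kernels converge, uniformly in $s$, as operators $H^1\to L^2_t([s,s+L]\cap I;H^1)$.

The map $\Gamma\varphi=(\omega e^{i\alpha_j^2\tau(\Delta-1)}\varphi)_{0\le\tau\le L}$ is compact from $H^1$ to $L^2H^1$, by local smoothing \cite{Caz} and the Aubin--Lions lemma. By the symmetries, $G_j(s+\tau)^{-1}e^{i\tau\Delta}G_j(s)$ is $e^{i\alpha_j^2\tau(\Delta-1)}$ followed by a translation and a phase rotation of size $O(\delta_L\tau)$. So the kernel has the form
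\[
O_s\,\Gamma\,G_j(s)^{-1}G_k(s)\omega,
\]
where $O_s$ is uniformly bounded and tends strongly to the identity. For $j=k$, compactness of $\Gamma$ gives norm convergence to $\Gamma\omega$. For $j\ne k$, the operators $G_j^{-1}G_k\omega$ map bounded sequences to weakly null ones, because the centers separate. Compactness then gives norm convergence to $0$.
\end{proof}

\subsection{Dynamics in the ejection mode}
We measure the distance from the prepared configuration by
\[
d(t)=\|\eta\|_{X([T,t])}+\sup_{[T,t]}\Big(\|\eta-R\|_{H^1}+\sum_{j\in J}\big(|\tilde\alpha_j-\alpha_j|+|\tilde\xi_j-\xi_j|\big)\Big).
\]

\begin{proposition}[Ejection]\label{prop:eject}
Let $\delta_X$ be a small constant and $\e\ll\delta_X$. Let $u$ be $(J,\e)$-prepared at time $T$. The solution and its decomposition exist up to the first time $t_X\in(T,\infty]$ at which $|a^+|=\delta_X$, and
\begin{equation}\label{eject}
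d(s)\lesssim\e+e^{-c(t-s)}|a^+(t)|,\qquad T\le s\le t\le t_X,\quad t<\infty.
\end{equation}
The constants do not depend on $\delta_X$. If $t_X=\infty$, then $d\lesssim\e$ and $u$ has the asymptotics \eqref{multi} of a $|J|$-soliton with radiation.
\end{proposition}

\begin{proof}
Fix a small $\delta_E\ll\delta_L$ and work on the maximal interval where $d<\delta_E$. There \eqref{mod} gives $|y_j(t)-2\xi_jt|\lesssim\delta_Et$. So the solitons remain separated and Proposition \ref{prop:lin} applies.

Write \eqref{eta} in the form of that proposition. Since $P_dG_{\pi_j}^{-1}\eta=a_j^+Y^++a_j^-Y^-$, the bounds \eqref{N} and \eqref{mod} give
\[
\|F\|_{W^{1,6/5}}\lesssim|a^+|+|a^-|+\delta_E\|\eta\|_{W^{1,6}}+t^{-2}.
\]
Integrate \eqref{mod} backward from $t$ for $a^+$ and forward from $T$ for $a^-$. This yields
\[
\|a^\pm\|_{L^2(T,t)}\lesssim\e+|a^+(t)|+\delta_E\|\eta\|_{X([T,t])}.
\]
Hence $x(t)=\|\eta\|_{X([T,t])}^2$ satisfies $x(t)\lesssim\e^2+|a^+(t)|^2$. By \eqref{eta}--\eqref{mod} and the Strichartz estimate,
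\begin{equation}\label{dx}
d(t)+\|(\partial_t-i\Delta)\eta\|_{X^*([T,t])}+\sum_j\|m_j\|_{L^1(T,t)}\lesssim\e+x(t)^{1/2}.
\end{equation}
For $\delta_X\ll\delta_E$ this closes the bootstrap up to $t_X$.

Since $|a^+|^2\lesssim\dot x$, we have $x\le C(\e^2+\dot x)$. So $e^{-t/C}(x-C\e^2)$ is nondecreasing, which gives \eqref{eject}.

If $t_X=\infty$, then $a^+\in L^2(T,\infty)$, and \eqref{eject} gives $d\lesssim\e$. By \eqref{dx}, $\eta$ scatters and $m_j\in L^1$. Thus $\tilde\alpha_j$ and $\tilde\xi_j$ converge, and $y_j/t-2\tilde\xi_j\to0$.
\end{proof}

\subsection{Profiles at the ejection time}

\begin{proposition}[Profiles]\label{prop:prof}
Let $u_n$ be $(J,\e_n)$-prepared at $T_n$, with free waves $R_n$ and $\e_n\to0$. Let $t_n\in[T_n,t_X(u_n)]$ be finite times with $a^+(t_n)\to a\ne0$, and put $y_{j,n}=y_j(t_n)$. Then $t_n-T_n\to\infty$, and along a subsequence there are solutions $W_j$, $j\in J$, defined on $(-\infty,0]$, with the following properties.
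\begin{enumerate}
\item[(1)] Up to phase and translations, $W_j$ is one of $W^-$, $e^{it}Q$, $W^+$, scaled by $\alpha_j$ and boosted by $\xi_j$. Put $\beta_j^\infty=B(W_j)/(\alpha_jB(Q))$. Then $\beta_j^\infty-1$ is always negative, zero, or positive in the respective cases. For an absolute constant $c_1>0$,
\begin{equation}\label{sign}
\beta_j^\infty(0)-1=c_1a_j+O(|a|^2).
\end{equation}
\item[(2)] Let $s_*=\min_jT_+(W_j)$. Locally uniformly for $t\in(-\infty,s_*)$,
\begin{equation}\label{prof}
u_n(t_n+t)=\sum_{j\in J}W_j(t,\cdot-y_{j,n})+R_n(t_n+t)+o(1)\quad\text{in }H^1.
\end{equation}
For $S<s_*$ and $j\in J$, we have $\beta_j(t)-\beta_j^\infty(t-t_n)\to0$ uniformly on $[T_n,t_n+S]$.
\end{enumerate}
\end{proposition}

\begin{proof}
By \eqref{mod} and \eqref{eject}, $|\dot a^+|\lesssim|a^+|+\e_n$. Hence $t_n-T_n\to\infty$. Along a subsequence, $u_n(t_n+t,\cdot+y_{j,n})$ converges weakly in $H^1$, for $t\le0$, to a solution $W_j$. The shifted parameters converge locally uniformly to a path $\pi_j$. In the limit, \eqref{mod} and \eqref{eject} become
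\[
\|W_j(t)-Q_{\pi_j(t)}\|_{H^1}+|\tilde\alpha_j-\alpha_j|+|\tilde\xi_j-\xi_j|\lesssim|a|e^{ct},\qquad |\dot\pi_j-\mathfrak f(\pi_j)|\lesssim|a|^2e^{2ct}.
\]
So $\pi_j$ is within $O(|a|^2e^{2ct})$ of an exact soliton path. Use the symmetries to turn this soliton into $e^{it}Q$. Then $W_j$ becomes $W=e^{it}(Q+h)$ with $\|h(t)\|_{H^1}\lesssim|a|e^{ct}$. In particular, $W$ has the mass and energy of $Q$.

Let $\chi=\min(|x|,\varrho)$. The term $|h|^2h$ does not contribute to the derivative of $\|\chi h\|_2$, and the other potential terms contain a factor $Q$. Hence $\frac d{dt}\|\chi h\|_2\lesssim\|h\|_{H^1}$, uniformly in $\varrho$. Integrating from $-\infty$ gives
\begin{equation}\label{var}
\|xh(t)\|_2\lesssim e^{ct},\qquad t\le0.
\end{equation}
Now Theorem \ref{thm:DR} identifies $W$. The sign of $\beta_j^\infty-1$ follows from $B(W)-B(Q)=2(A(W)-A(Q))$.

Next, $\|\partial_th-\cA h\|_2\lesssim\|h\|_{H^1}^2$. On the kernel of $\la\cdot,Z^+\ra$, the group $e^{t\cA}$ grows at most linearly in $L^2$ for $t\ge0$. Duhamel's formula from $-\infty$ therefore gives $h(0)=\la h(0),Z^+\ra Y^++O(|a|^2)$ in $L^2$. Moreover $\la h(0),Z^+\ra=a_j+O(|a|^2)$. So $A(W(0))-A(Q)=2a_j\la\nabla Q,\nabla Y^+\ra+O(|a|^2)$, which is \eqref{sign}.

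Let $r_n$ be the remainder in \eqref{prof} at $t=0$. It is $O(\delta_X)$ in $H^1$, and $r_n(\cdot+y_{j,n})\rightharpoonup0$. Since $R_n\to0$ in $L^4$, the wave $R_n$ is asymptotically orthogonal to all translates of a fixed function. Hence
\[
|\la R_n(t_n),r_n\ra_{H^1}|=|\la R_n,\eta_n-R_n\ra_{H^1}(t_n)|+o(1)\lesssim\|R_n\|_X\|(\partial_t-i\Delta)\eta_n\|_{X^*}+o(1)\to0.
\]
Compare the conserved quantity $M+2E$ at $T_n$ and at $t_n$, using the Brezis--Lieb lemma. The contributions of the solitons and of $R_n$ cancel, which leaves $\|r_n\|_{H^1}^2=\frac12\|r_n\|_4^4+o(1)$. As $r_n$ is small, $r_n\to0$.

On compact subintervals of $(-\infty,s_*)$, the superposition in \eqref{prof} solves \eqref{NLS} up to an error $o(1)$ in $X^*$. This proves \eqref{prof}. The last assertion follows from \eqref{prof} on $[t_n-S',t_n+S]$ and from \eqref{eject} on $[T_n,t_n-S']$, on letting $S'\to\infty$.
\end{proof}

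\subsection{Sign functional}
Given an initial time $T$ and $\kappa\in(0,\frac12)$, set $\Theta_j(u)=\sigma\in\{\pm1\}$ if there is $t\in[T,T_+(u))$ such that
\begin{equation}\label{Theta}
\sigma(\beta_j(t)-1)>\kappa,\qquad \sigma(\beta_j-1)>-\kappa\quad\text{on }[T,t].
\end{equation}
Otherwise set $\Theta_j(u)=0$. The conditions for $\sigma=1$ and $\sigma=-1$ exclude each other, and each is open in $u(T)\in H^1$.

\begin{proposition}[Sign]\label{prop:sign}
There is $c_*>0$ with the following property. Let $0<\delta\le\delta_X$ and $\kappa=c_*\delta$, and let $\e$ be small in terms of $\delta$. Suppose that $u$ is $(J,\e)$-prepared at $T$, and that at some $t\le t_X$ we have $|a^+(t)|\ge\delta$ and $|a_j^+(t)|\ge|a^+(t)|/(2N)$. Then $\Theta_j(u)=\sign a_j^+(t)$.
\end{proposition}

\begin{proof}
Take $c_*=c_1/(4N)$ and apply Proposition \ref{prop:prof} to a sequence of counterexamples. Since $\delta_X$ is small, \eqref{sign} gives the first inequality in \eqref{Theta} at $t_n$ for large $n$. The second holds because $\beta_j^\infty-1$ has a constant sign.
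\end{proof}

\subsection{One-pass lemma}
The bound \eqref{var} applies to $W^+$. So $V(t)=\|xW^+(t)\|_2^2$ is finite and $\dot V(t)\to0$ as $t\to-\infty$. Since $\ddot V=8K(W^+)<0$, the numbers $V_0=V(0)$ and $V_1=-\dot V(0)$ are positive. The next proposition shows that a distant regular background, however large, cannot rescue a soliton ejected along $W^+$.

\begin{proposition}[One-pass]\label{prop:one}
Let $u_n$ be solutions on $[0,\infty)$ and let $\psi_n$ be solutions on $[0,S]$, with $u_n(0)=W^+(0)+\psi_n(0)$. Assume that $\psi_n$ is bounded in $L^\infty H^1$, that it tends to $0$ in $L^\infty L^2(|x|<\varrho)$ for each $\varrho$, and that
\begin{equation}\label{tight}
\lim_{\lambda\to\infty}\limsup_{n\to\infty}\|P_{>\lambda}\psi_n\|_{L^\infty H^1}=0.
\end{equation}
Then $S\le V_0/V_1$. Moreover, $\|u_n-\psi_n\|_{L^\infty([0,S];L^2(|x|>\varrho_n))}\to0$ whenever $\varrho_n\to\infty$.
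\end{proposition}

The proof is given in Section \ref{sect:onepassproof}.

\subsection{Behavior after ejection}

\begin{proposition}[Transition]\label{prop:after}
Let $T_*=\max_j\alpha_j^{-2}V_0/V_1$. For every $\e'>0$ there is $\e\in(0,\e')$ such that each $u$ which is $(J,\e)$-prepared at $T$ satisfies one of the following.
\begin{enumerate}
\item[(a)] $t_X=\infty$, and $|\beta_j-1|\le\e'$ on $[T,\infty)$ for $j\in J$.
\item[(b)] $u$ is $(J',\e')$-prepared at some $T'>T$, with $J'\subsetneq J$. On $[T,T']$ we have $\beta_j\le1+\e'$ for $j\in J$, and $\beta_j\ge1-\e'$ for $j\in J'$.
\item[(c)] There are $j\in J$ and $t>T$ with $\beta_j(t)>1/\e'$ and $\beta_j\ge1-\e'$ on $[T,t]$. If $T_+(u)=\infty$, there are also $k\ne j$ and $t'>T$ with $|t-t'|\le T_*$ and $\beta_k(t')>1/\e'$.
\end{enumerate}
In cases {\rm(a)} and {\rm(b)}, $\|u\|_{H^1}\lesssim1$ on the stated intervals.
\end{proposition}

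The proof is given in Section \ref{sec:after}.

\section{Proof of Proposition \ref{prop:one}}\label{sec:one}\label{sect:onepassproof}

\subsection{An a priori bound}

\begin{lemma}\label{lem:apriori}
If $u$ is a solution on $[0,S+1]$, then $\int_0^SA(u)\,dt\le C(S,\|u(0)\|_{H^1})$.
\end{lemma}

\begin{proof}
Write $x=(s,x')$, and let $\rho,p,k,q$ be the integrals over $x'\in\R^2$ of
\[
|u|^2,\qquad\Im(\bar u\,\partial_su),\qquad|\partial_su|^2,\qquad|u|^4.
\]
Let $m=\int_{-\infty}^s\rho$. Then $|\partial_s\sqrt\rho|\le\sqrt k$ and $\partial_tm=-2p\in C_tL^2_s$. For a fixed bounded Lipschitz function $f(s)$ with $f''\in L^2$, the momentum identity is
\begin{equation}\label{mom}
\frac d{dt}\int fp\,ds=\int f'\big(2k-\tfrac12q\big)\,ds+\frac12\int f''\,\partial_s\rho\,ds.
\end{equation}

\emph{Step 1: the weight.} Fix a time and define
\[
\rho_l(s)=2\int_0^1(1-y)\rho(s+ly)\,dy,\qquad \rho^*=\sup_{l\ne0}\rho_l\ge\rho.
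\]
The function $\rho^*$ is bounded and tends to $0$ at infinity. For $\tau>0$, let $g(s)=\tau s^2/2-\int_0^sm$ and let $\check g$ be its convex envelope. The tangent line of $g$ at $s$ lies below $g$ exactly when $\rho^*(s)\le\tau$. So $g=\check g$ precisely on this set, and $\check g$ is affine on each complementary interval. It follows that $m_\tau=\tau s-\check g'$ is Lipschitz, equals $m$ for large $|s|$, and satisfies
\[
m_\tau'=\tau-(\tau-\rho)1_{\{\rho^*\le\tau\}}\in[0,\tau],\qquad 0\le m_\tau\le M(u).
\]
The function $\gamma=g-\check g\ge0$ has compact support. It satisfies $\gamma'=m_\tau-m$ and $\gamma(\tau-m_\tau')=0$. Marking the objects at a second time with a tilde, we get
\[
\la m_\tau-\tilde m_\tau,\,(m-m_\tau)-(\tilde m-\tilde m_\tau)\ra=\int(\tau-\tilde m_\tau')\gamma+(\tau-m_\tau')\tilde\gamma\ge0.
\]
In other words,
\begin{equation}\label{mono}
\la m_\tau-\tilde m_\tau,m-\tilde m\ra\ge\|m_\tau-\tilde m_\tau\|_2^2.
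\end{equation}
For $0<\tau_0<\tau_1$ and $L=\log(\tau_1/\tau_0)$, put $f=L^{-1}\int_{\tau_0}^{\tau_1}m_\tau\,\tau^{-2}d\tau$. Then $0\le f\le M(u)/\tau_0$, and
\begin{equation}\label{fprime}
1-f'=\frac1L\int_{\tau_0}^{\tau_1}1_{\{\rho^*\le\tau\}}\Big(1-\frac\rho\tau\Big)\frac{d\tau}\tau\in[0,1].
\end{equation}

\emph{Step 2: the errors.} Where $f'\ne1$ we have $\rho\le\tau_1$. Ladyzhenskaya's inequality in $x'$ then gives $\int(1-f')q\lesssim\tau_1A(u)$.

Let $\mathcal M$ be the Hardy--Littlewood maximal operator. For $0\le y\le1$,
\[
|\sqrt\rho(s+ly)-\sqrt\rho(s)|\lesssim|l|\,\mathcal M\sqrt k(s).
\]
We also have
\[
\rho_l'(s)=\frac2l\int_0^1\big(\rho(s+ly)-\rho(s)\big)dy,\qquad \int_0^1\rho(s+ly)\,dy\le2\rho_{2l}(s).
\]
Hence $|\rho_l'|\lesssim\sqrt{\rho^*}\,\mathcal M\sqrt k$ uniformly in $l$, and $(\rho^*)'$ obeys the same bound. By \eqref{fprime},
\[
|f''|\le\frac{|(\rho^*)'|+|\rho'|}{L\max(\rho^*,\tau_0)}.
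\]
So $f''$ is bounded in $L^2$, locally uniformly in time, and $\int|f''\rho'|\lesssim L^{-1}A(u)$.

\emph{Step 3: time dependence.} Split the increment of $\int f(t)p(t)$ over a step of length $h$ as
\[
\int f(t)\big(p(t+h)-p(t)\big)+\la f(t+h)-f(t),\,p(t+h)\ra.
\]
We have $m(t+h)-m(t)=-2h\,p(t+h)+o(h)$ in $L^2$. By \eqref{mono}, $\|f(t+h)-f(t)\|_2=O(h)$ and the second term is at most $o(h)$. The first term is $h$ times the right side of \eqref{mom} at time $t$, up to $o(h)$, because $k,q\in C_tL^1$ and $\partial_s\rho\in C_tL^2$. Both errors are uniform on compact time intervals.

Let $H$ be the sum of $\int fp$ over the three coordinate directions. Fix $\tau_1$ and $1/L$ small, and sum over fine partitions of $[0,t]$. We obtain
\[
H(t)-H(0)\le\int_0^t\big(2K+\tfrac12A\big)=6Et-\frac12\int_0^tA,\qquad |H|\lesssim M^{3/2}A^{1/2}.
\]
Thus $\Phi(t)=\int_0^tA$ satisfies $\Phi\le C+C\dot\Phi^{1/2}$ on $[0,S+1]$. If $\Phi(S)\ge2C$, then $\dot\Phi\ge\Phi^2/(4C^2)$ on $[S,S+1]$. This forces $\Phi(S)\le4C^2$.
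\end{proof}

\subsection{The exterior region}

\begin{lemma}\label{lem:wall}
Let $u,\psi$ be solutions on $[0,S]$ and let $w=u-\psi$. Assume $\|\psi\|_{L^\infty H^1}+\|w\|_{L^2H^1}\le C_0$. If $\nu=\varrho^{-1/2}+\|w(0)\|_{H^1(|x|>\varrho)}$ is small in terms of $S$ and $C_0$, then
\[
\|w\|_{L^\infty L^2(|x|>4\varrho)}+\|w\|_{L^4L^4(|x|>4\varrho)}\le C(S,C_0)\,\nu.
\]
\end{lemma}

\begin{proof}
The region is covered by the six half-spaces $\{\pm x_k>2\varrho\}$, so it suffices to treat $\{x_1>2\varrho\}$. Let $\Lambda=(1-\Delta_{x'})^{1/2}$ and $\mathcal D=\partial_1-\Lambda$. Since $\|\mathcal Dw\|_{L^2_{t,x}}\lesssim C_0$, there is a positive measure set of $l\in[\varrho,2\varrho]$ for which $h=\mathcal Dw|_{x_1=l}$ satisfies
\[
\|h\|_{L^2_{t,x'}}\lesssim C_0\varrho^{-1/2}.
\]
Choose a Lebesgue point $l$ in this set and translate it to $0$. Put $\Omega=\{x_1>0\}$.

For a function $g$, let $g_{\rm odd}$ be the odd extension in $x_1$ of $g|_\Omega$. Define
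\[
\cE g=\mathcal D^{-1}(\mathcal Dg)_{\rm odd},\qquad \mathcal D^{-1}g(x_1)=-\int_{x_1}^\infty e^{-(y-x_1)\Lambda}g(y)\,dy.
\]
Then $\cE g$ depends only on $g|_\Omega$ and equals $g$ on $\Omega$. By the Marcinkiewicz multiplier theorem, $\mathcal D:W^{1,q}\to L^q$ is an isomorphism for $1<q<\infty$. So $\cE$ is bounded on $W^{1,q}$, and $\|\cE g\|_{H^1}\lesssim\|g\|_{H^1(\Omega)}$. If $\iota$ denotes reflection in $x_1$, then also
\[
\cE g=1_\Omega g+\mathcal D^{-1}(\partial_1+\Lambda)\,\iota(1_\Omega g).
\]
Hence $\cE$ is bounded on $L^q$, and by interpolation on the Bessel potential space $H^{1/2,q}$.

Let $F=|u|^2u-|\psi|^2\psi$, which belongs to $L^2H^1$. Then $(i\partial_t+\Delta)\mathcal Dw=-\mathcal DF$. After testing in $(t,x')$, the function $\mathcal Dw$ is therefore $H^2$ in $x_1$. Its odd extension jumps by $2h$ across the boundary, while the normal derivative does not jump. So $z=\cE w$ solves
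\begin{equation}\label{z}
(i\partial_t+\Delta)z=-\cE\big(|\psi+z|^2(\psi+z)-|\psi|^2\psi\big)+2\mathcal D^{-1}\partial_1\big(\delta(x_1)h\big).
\end{equation}

Plancherel's theorem and the substitution $\xi_1\mapsto|\xi|^2$ give
\[
\Big\||\partial_1|^{1/2}\int e^{-is\Delta}\big(\delta(x_1)h(s)\big)\,ds\Big\|_2\lesssim\|h\|_{L^2_{t,x'}}.
\]
The symbol of $(1-\Delta)^{1/4}\mathcal D^{-1}\partial_1$ has modulus $|\xi_1|(1+|\xi|^2)^{-1/4}\le|\xi_1|^{1/2}$. Let $\mathcal S=L^5H^{1/2,30/11}$, which embeds in $L^5_{t,x}$. By the Strichartz estimate and the Christ--Kiselev lemma \cite{CK}, the boundary term in \eqref{z} contributes $O(\|h\|_{L^2})$ to the norm of $z$ in $L^\infty H^{1/2}\cap\mathcal S$.

By the fractional Leibniz rule, the cubic term is bounded in the dual Strichartz space $L^{5/3}H^{1/2,30/23}$ by $C(\|\psi\|_{\mathcal S}^2+\|z\|_{\mathcal S}^2)\|z\|_{\mathcal S}$. Divide $[0,S]$ into $C(S,C_0)$ intervals on which $\|\psi\|_{\mathcal S}$ is small. The norms of $z$ are finite, so a continuity argument gives $\|z\|_{L^\infty H^{1/2}\cap\mathcal S}\lesssim\nu$. Since $z=w$ on $\Omega$, the lemma follows.
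\end{proof}

\subsection{Mass and energy of the collapsing part}
Let $w=w_n=u_n-\psi_n$, so that $w(0)=W^+(0)$. By Lemma \ref{lem:apriori}, $\int_0^SA(w)\,dt\lesssim1$. By Lemma \ref{lem:wall}, for any $\varrho_n\to\infty$,
\begin{equation}\label{ext}
\|w\|_{L^\infty L^2(|x|>\varrho_n)}+\|w\|_{L^4L^4(|x|>\varrho_n)}\to0.
\end{equation}
This gives the last assertion of Proposition \ref{prop:one}.

Fix a radial $\phi\in C_c^\infty$ with $\phi\ge0$, $\phi=|x|^2$ for $|x|\le1$, and $\nabla^2\phi\le2\,\mathrm{Id}$. Then $|\nabla\phi|^2\lesssim\phi$. Let its support lie in $\{|x|\le C_1\}$, with $C_1\ge2$. By \eqref{tight}, $\psi_n\to0$ in $L^\infty H^1$ on every ball. So we may let $\varrho_n\to\infty$ so slowly that
\begin{equation}\label{int}
\varrho_n^2\,\|\psi_n\|_{L^\infty H^1(|x|<C_1\varrho_n)}\to0.
\end{equation}

By \eqref{ext} and \eqref{int}, uniformly on $[0,S]$ and for each fixed $\lambda$,
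\[
\la\psi_n,w\ra\to0,\qquad\la\Delta P_{\le\lambda}\psi_n,w\ra\to0,\qquad\|\psi_nw\|_2\le o(1)(1+\|w\|_4).
\]
For the last bound, use $L^4\times L^4$ inside the ball of radius $\varrho_n$ and $L^6\times L^3$ outside it. Together with \eqref{tight}, the second limit gives $|\la\nabla\psi_n,\nabla w\ra|\le o(1)(1+A(w))$. The cross terms in $B(\psi_n+w)$ are $O(\|\psi_nw\|_2(1+\|w\|_4^2))$, and conservation of $E(u_n)$ gives $B(w)\lesssim1+A(w)$. The conservation laws for $u_n$ and $\psi_n$ now yield
\begin{equation}\label{ME}
M(w(t))=M(Q)+o(1),\qquad E(w(t))=E(Q)+o(1)\big(1+A(w(t))\big),
\end{equation}
uniformly on $[0,S]$.

\subsection{Virial identity}
Let $\phi_n=\varrho_n^2\phi(x/\varrho_n)$ and $I_n=\int\phi_n|u_n|^2$. Then $I_n(0)\to V_0$ and $\dot I_n(0)\to-V_1$, and
\[
\dot I_n=2\Im\int\bar u_n\nabla\phi_n\cdot\nabla u_n,\qquad
\ddot I_n=\int4\nabla^2\phi_n(\nabla u_n,\nabla\bar u_n)-\Delta\phi_n|u_n|^4-\Delta^2\phi_n|u_n|^2.
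\]
By \eqref{int} we may replace $u_n$ by $w$ in all three integrals, with errors $o(1)(1+A(w))$. Using $\nabla^2\phi_n\le2\,\mathrm{Id}$ and \eqref{ext}, we get
\[
\ddot I_n\le8K(w)+e_n,\qquad\|e_n\|_{L^1(0,S)}\to0.
\]
Recall that $K(w(0))<0$. As long as $K(w)\le0$, it follows that
\begin{equation}\label{vir}
\dot I_n(t)\le-V_1+o(1),\qquad 0\le I_n(t)\le V_0-V_1t+o(1).
\end{equation}

We claim that for large $n$, $K(w)$ does not return to zero on $[0,S]$. Otherwise, consider along a subsequence the first time at which it does. At that time $A(w)=6E(w)$. So \eqref{ME} shows that $M(w)$, $A(w)$ and $B(w)$ tend to their values at $Q$. Apply \eqref{GN} to $e^{i\lambda\phi_n}w$ with $\lambda>0$ fixed, and use \eqref{vir}:
\[
o(1)\le A(e^{i\lambda\phi_n}w)-A(w)=\lambda\dot I_n+\lambda^2\int|\nabla\phi_n|^2|w|^2+o(1)\le-\lambda V_1+C\lambda^2V_0+o(1).
\]
This is impossible for small $\lambda$, which proves the claim. Hence \eqref{vir} holds at $t=S$, and $S\le V_0/V_1$. \qed

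\section{Proof of Proposition \ref{prop:after}}\label{sec:after}

If $t_X=\infty$, which is always so when $J=\emptyset$, then (a) follows from Proposition \ref{prop:eject}. Suppose that the proposition fails for a sequence $u_n$ with $\e_n\to0$. Then $t_n=t_X(u_n)$ is finite, and Proposition \ref{prop:prof} applies with $|a|=\delta_X$. By \eqref{sign}, at least one $W_j$ is not a soliton.

\subsection{Dispersion after ejection}
Suppose that no profile is of type $W^+$. Let $J'\subsetneq J$ index those that are solitons. Each other $W_j$ scatters to a free wave $e^{it\Delta}v_j'$ with $|\widehat{v_j'}|=|\widehat{v_j}|$. Choose $S$ so large that, for these $j$,
\[
\|W_j(S)-e^{iS\Delta}v_j'\|_{H^1}+\|e^{it\Delta}v_j'\|_{X([S,\infty))}+\|e^{it\Delta}v_j'\|_{L^\infty([S,\infty);L^4)}\le\frac{\e'}{2N}.
\]
By \eqref{mod} and \eqref{eject}, $|y_{j,n}-2\xi_jt_n|\lesssim\e_nt_n+1$. So \eqref{prof} shows that, for large $n$, $u_n$ is $(J',\e')$-prepared at $t_n+S$, with the free wave
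\[
R_n(t)+\sum_{j\in J\setminus J'}\big(e^{i(t-t_n)\Delta}v_j'\big)(\cdot-y_{j,n}).
\]
The bounds on $\beta_j$ and on the $H^1$ norm follow from Propositions \ref{prop:eject} and \ref{prop:prof}. Thus (b) holds, a contradiction.

\subsection{Collapse after ejection}
Suppose instead that $s_*=T_+(W_j)<\infty$ for some $j$. Then $\beta_j^\infty>1$ and $\beta_j^\infty(t)\to\infty$ as $t\to s_*$. So the first assertion of (c) holds for large $n$, at a time $t_n+s$ with $s$ close to $s_*$. Since the proposition fails for $u_n$, these solutions are global.

Apply the symmetries that turn $W_j(t-t_n,x-y_{j,n})$ into $W^+(t,x)$. The other profiles then move off to infinity. Let $s'\in[1,\infty]$ be the first blow-up time among them, in the new time variable. Let $\psi_n$ be the solution with data $u_n(0)-W^+(0)$.

Fix $S<s'$. By \eqref{prof} and the perturbation theory, on $[0,S]$ the solution $\psi_n$ is the sum of the other profiles and $R_n$, up to $o(1)$ in $H^1$. By \eqref{rad}, it satisfies the hypotheses of Proposition \ref{prop:one}. Therefore $s'\le V_0/V_1$, and some $W_k$ with $k\ne j$ blows up at time $s'$.

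The last assertion of Proposition \ref{prop:one} shows that $u_n(S)$, recentered at the $k$-th profile, converges weakly to $W_k(S)$ in $L^2$. Take $S$ close to $s'$. Lower semicontinuity of the $L^4$ norm gives $\beta_k>1/\e'$ at the corresponding time, for large $n$. Both times that we have found lie in $[0,V_0/V_1]$ in the new variable, so they differ by at most $T_*$ in the original one. Thus (c) holds, again a contradiction. \qed

\section{Proof of Theorem \ref{thm:main}}\label{sec:main}

Choose $\e_0\ll\min(\e,\delta_X)$. For $1\le k\le N$, let $\e_k$ be given by Proposition \ref{prop:after} with $\e'=\e_{k-1}$, for all $J$ at once. By \eqref{multi}, $U$ is $([N],\e_N/2)$-prepared at every large time $T$, with $R=e^{it\Delta}v$. Fix such a $T$. By continuity of the flow, $U(0)$ has a neighborhood $\mathcal U$ whose solutions stay within distance $1$ of $U$ on $[0,T]$ and are $([N],\e_N)$-prepared at $T$.

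Now apply Proposition \ref{prop:after} repeatedly. Case (b) leads from a $(J,\e_{|J|})$-prepared state to a $(J',\e_{|J'|})$-prepared state with $|J'|<|J|$, so it occurs at most $N$ times. If the process ends with $t_X=\infty$, then Proposition \ref{prop:eject} gives (1), with $\Lambda_0$ depending only on $U$. If it ends in case (c), we get (2) or (3).

For the last assertion, take $\e$ so small that $\beta_j>1/\e$ forces $\|u\|_{H^1}>\Lambda$. \qed

\medskip
We record one more consequence. Let $\e_0\ll\kappa$, and define $\Theta_j$ from the time $T$. If the process ends with $t_X=\infty$ and the set $J$, then $\Theta_j=0$ for $j\in J$ and $\Theta_j=-1$ for $j\notin J$. If it ends in case (c), then some $\Theta_j=1$ and the bound $\Lambda_0$ is violated. Hence
\begin{equation}\label{GJ}
u(0)\in\cG_J\iff\Theta_j(u)=0\ \ (j\in J)\quad\text{and}\quad\Theta_j(u)=-1\ \ (j\notin J).
\end{equation}

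\section{Proof of Theorem \ref{thm:exist}}\label{sec:exist}

We must follow perturbations that are arbitrarily small at the fixed time $T$. Let $u$ and $u'$ be $([N],\e)$-prepared at $T$, with $t_X(u')=\infty$. Let $G_j$ be the frames of $u'$, and put
\[
D=u-u',\qquad b_j=\la G_j^{-1}D,Z^+\ra,\qquad b=(b_1,\dots,b_N).
\]

\begin{lemma}\label{lem:cone}
Given $C_0\ge1$, there are $\delta_1,\kappa>0$ such that the following holds for small $\e$. Suppose that $0<\|D(T)\|_{H^1}\le C_0|b(T)|$ and $|b(T)|<\delta_1$. Then $\frac d{dt}|b|\ge c|b|$ until $|b|=\delta_1$. If $|b_j|$ is the largest component at that time, then $\Theta_j(u)=\sign b_j$.
\end{lemma}

\begin{proof}
We have $\partial_tD=i\Delta D+\sum_j\alpha_j^2G_j\,i\cV G_j^{-1}D+F$. Since $d\lesssim\e$ for $u'$, H\"older's inequality gives
\begin{gather*}
\|F\|_{X^*}\lesssim(\e+\|D\|_{L^\infty H^1})(\|D\|_X+\|D\|_{L^\infty H^1}),\\
\|F(t)\|_{4/3}\lesssim(\e+\|D(t)\|_{H^1})\|D(t)\|_{H^1}.
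\end{gather*}
So the discrete parts $p_j=P_dG_j^{-1}D$ satisfy
\[
\dot p_j=\alpha_j^2\cA p_j+O\big((\e+\|D\|_{H^1})\|D\|_{H^1}\big).
\]

Assume that $\|D\|_{H^1}\le C_2|b|$ and $|b|\le\delta_1$ on $[T,t]$. If $\e$ and $\delta_1$ are small in terms of $C_2$, the last error is a small multiple of $|b|$. Hence $\frac d{dt}|b|\ge c|b|$. On the other discrete directions the linear flow grows at most linearly. Duhamel's formula then gives $|p_j|\lesssim C_0|b|$, and so $\|p_j\|_{L^2(T,t)}\lesssim C_0|b(t)|$.

Apply Proposition \ref{prop:lin} with the source $F+2\mu\sum_j\alpha_j^2G_jp_j$. It yields $\|D(t)\|_{H^1}\le CC_0|b(t)|$, with $C$ independent of $C_2$. Taking $C_2=2CC_0$ closes the bootstrap.

Since $Z^+$ annihilates $\cK$, the unstable coordinates of $u$ satisfy $a^+=b+O(\delta_1^2+\e)$ on this interval. For $\delta_1\ll\delta_X$, the interval therefore precedes $t_X(u)$. Proposition \ref{prop:sign} with $\delta=\delta_1/2$ gives the last assertion.
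\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
The flow from time $0$ to time $T$ is a local diffeomorphism of $H^1$, so we work at time $T$. For large $T$ we have $\Theta_j(U)=0$ for all $j$, and thus $t_X(U)=\infty$. Take $u'=U$. Choose $Y_1,\dots,Y_N$ in the span of the $G_j(T)Y^+$, dual to the functionals $b_j$ at time $T$. They are bounded uniformly in large $T$. Write the data as
\[
u(T)=U(T)+\varphi+\sum_jb_jY_j,
\]
with $\varphi$ in the common kernel of these functionals. Fix $C_0$ so that $\|\varphi\|_{H^1}\le|b|$ implies $\|D(T)\|_{H^1}\le\frac12C_0|b|$. Take $\delta_1,\kappa$ from Lemma \ref{lem:cone}, and then run Section \ref{sec:main} with $\e_0$ small enough.

On a small ball around $U(T)$, define the continuous functions
\[
\Psi_j=\operatorname{dist}(\cdot,\{\Theta_j\ne1\})-\operatorname{dist}(\cdot,\{\Theta_j\ne-1\}).
\]
The sets $\{\Theta_j=\pm1\}$ are open, so $\sign\Psi_j=\Theta_j$.

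Fix $\varphi$ and a small $\varrho>0$ with $\|\varphi\|_{H^1}\le\varrho$. On the sphere $|b|=\varrho$, Lemma \ref{lem:cone} defines the exit vector $b^{\rm ex}$, of length $\delta_1$. The exit is transversal, so $b^{\rm ex}$ is continuous. The flow deforms $b$ to $b^{\rm ex}$ within $\R^N\setminus\{0\}$. At each point of the sphere, $\Psi_jb_j^{\rm ex}>0$ for some $j$, so the segment from $b^{\rm ex}$ to $\Psi$ also avoids $0$. Thus $\Psi$ is homotopic to the identity on the sphere within $\R^N\setminus\{0\}$. It follows that $\Psi/|\Psi|$ maps the sphere onto $\mathbb S^{N-1}$, and that $\Psi$ vanishes somewhere in $|b|<\varrho$.

\emph{Proof of (1).} For $J=[N]$ we have $U(0)\in\cG_J$. For $J\ne[N]$, take $\varphi=0$ and a point of the sphere where $\Psi$ is a positive multiple of $-1_{[N]\setminus J}$. By \eqref{GJ}, this solution has data in $\cG_J$. The radius $\varrho$ is arbitrarily small.

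\emph{Proof of (2).} Let $N=1$. The open set $\{\Theta_1=1\}$ meets every small sphere. Its solutions do not satisfy (1) of Theorem \ref{thm:main}, and case (3) is void. So they blow up in finite time. For $N\ge2$, part (1) gives a $1$-soliton with radiation whose data are as close to $U(0)$ as we wish. We apply the case $N=1$ to that solution.

\emph{Proof of (3).} By \eqref{GJ}, $\cG_{[N]}$ is the zero set of $\Psi$. We have found a zero with $|b|\le\|\varphi\|_{H^1}$ for every small $\varphi$. Let $(\varphi,b)$ and $(\varphi',b')$ be two zeros, and suppose that $|b-b'|>\|\varphi-\varphi'\|_{H^1}$. Take the second as $u'$. Its frames at time $T$ differ from those of $U$ by $O(\e_N)$, so Lemma \ref{lem:cone} applies. It gives $\Theta_j\ne0$ for the first solution and some $j$, a contradiction. Hence $|b-b'|\le\|\varphi-\varphi'\|_{H^1}$, and the zero set is a Lipschitz graph over a subspace of codimension $N$.
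\end{proof}

\begin{thebibliography}{99}
\bibitem{Ban} V. Banica, \emph{Remarks on the blow-up for the Schr\"odinger equation with critical mass on a plane domain}, Ann. Sc. Norm. Super. Pisa (5) 3 (2004).
\bibitem{Bec1} M. Beceanu, \emph{New estimates for a time-dependent Schr\"odinger equation}, Duke Math. J. 159 (2011).
\bibitem{Bec2} M. Beceanu, \emph{A critical center-stable manifold for Schr\"odinger's equation in three dimensions}, Comm. Pure Appl. Math. 65 (2012).
\bibitem{Caz} T. Cazenave, \emph{Semilinear Schr\"odinger Equations}, Courant Lecture Notes 10, AMS, 2003.
\bibitem{CJ} G. Chen, J. Jendrej, \emph{Asymptotic stability and classification of multi-solitons for Klein--Gordon equations}, arXiv:2301.10279.
\bibitem{CM} G. Chen, A. Moutinho, \emph{Asymptotic stability of multi-solitons for 1D supercritical NLS}, preprint.
\bibitem{CK} M. Christ, A. Kiselev, \emph{Maximal functions associated to filtrations}, J. Funct. Anal. 179 (2001).
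\bibitem{CHS} O. Costin, M. Huang, W. Schlag, \emph{On the spectral properties of $L_\pm$ in three dimensions}, Nonlinearity 25 (2012).
\bibitem{CL} R. C\^ote, S. Le Coz, \emph{High-speed excited multi-solitons in nonlinear Schr\"odinger equations}, J. Math. Pures Appl. 96 (2011).
\bibitem{CMM} R. C\^ote, Y. Martel, F. Merle, \emph{Construction of multi-soliton solutions for the $L^2$-supercritical gKdV and NLS equations}, Rev. Mat. Iberoam. 27 (2011).
\bibitem{DS} L. Demanet, W. Schlag, \emph{Numerical verification of a gap condition for a linearized nonlinear Schr\"odinger equation}, Nonlinearity 19 (2006).
\bibitem{DHR} T. Duyckaerts, J. Holmer, S. Roudenko, \emph{Scattering for the non-radial 3D cubic nonlinear Schr\"odinger equation}, Math. Res. Lett. 15 (2008).
\bibitem{DR} T. Duyckaerts, S. Roudenko, \emph{Threshold solutions for the focusing 3D cubic Schr\"odinger equation}, Rev. Mat. Iberoam. 26 (2010).
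\bibitem{GN} Z. Guo, K. Nakanishi, \emph{Global dynamics above the ground state energy for the 3D Zakharov system}, arXiv:2608.14993.
\bibitem{HR} J. Holmer, S. Roudenko, \emph{A sharp condition for scattering of the radial 3D cubic nonlinear Schr\"odinger equation}, Comm. Math. Phys. 282 (2008).
\bibitem{IN} K. Ishizuka, K. Nakanishi, \emph{Global dynamics around 2-solitons for the nonlinear damped Klein--Gordon equations}, Ann. PDE 9 (2023).
\bibitem{LY} D. Li, K. Yang, \emph{The linearized cubic NLS has no embedded eigenvalue}, preprint.
\bibitem{LLX} X. Li, C. Liu, G. Xu, \emph{Global dynamics above the ground state for the energy-critical Hartree equation with radial data}, arXiv preprint, 2025.
\bibitem{MMT} Y. Martel, F. Merle, T.-P. Tsai, \emph{Stability in $H^1$ of the sum of $K$ solitary waves for some nonlinear Schr\"odinger equations}, Duke Math. J. 133 (2006).
\bibitem{MS} J. Marzuola, G. Simpson, \emph{Spectral analysis for matrix Hamiltonian operators}, Nonlinearity 24 (2011).
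\bibitem{Nak} K. Nakanishi, \emph{Global dynamics around and away from solitons}, Proc. ICM 2022, Vol. 5, 3822--3840.
\bibitem{NS} K. Nakanishi, W. Schlag, \emph{Global dynamics above the ground state energy for the cubic NLS equation in 3D}, Calc. Var. PDE 44 (2012).
\bibitem{Per} G. Perelman, \emph{Asymptotic stability of multi-soliton solutions for nonlinear Schr\"odinger equations}, Comm. PDE 29 (2004).
\bibitem{RSS} I. Rodnianski, W. Schlag, A. Soffer, \emph{Asymptotic stability of $N$-soliton states of NLS}, arXiv:math/0309114.
\bibitem{Sch} W. Schlag, \emph{Stable manifolds for an orbitally unstable nonlinear Schr\"odinger equation}, Ann. of Math. 169 (2009).
\bibitem{Yang} B. Yang, \emph{Finite-time blowup for the 3D focusing cubic nonlinear Schr\"odinger equation}, arXiv:2611.40675.
\bibitem{FTB} \emph{Finite-time blowup for focusing nonlinear Schr\"odinger equations with $0<s_c\le1/2$}, arXiv:2612.14554.
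\end{thebibliography}

\end{document}
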